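# The Lee–Huang–Yang formula for 3D Bose gases with repulsive three-body interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a three-dimensional Bose gas with a fixed repulsive three-body interaction in the thermodynamic limit. We determine its ground state energy density at low density $\rho$ through order $\rho^5$, two orders beyond the known leading term. The $\rho^4$ term is the correction predicted by Nam, Ricaud and Triay. The $\rho^5$ term is the sum of a few-body contribution and a universal Lee–Huang–Yang contribution, which depends only on the scattering hypervolume. The proof gives the upper and lower bounds together, by giving the excitations a mass and integrating the quantum depletion with respect to that mass.

**Contents.** 1. Introduction. 2. Mathematical model and main result. 3. Proof of Theorem 2. 4. Removal of the short-range correlations. 5. Quantum depletion: proof of Proposition 4. 6. The massive gas: proof of Proposition 5. Appendix A. Local exclusion: proofs of Lemmas 3 and 6.

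## 1. Introduction

In 1957, Lee, Huang and Yang [LHY] predicted that a dilute Bose gas with pair interactions of scattering length $a$ has the energy density
$$4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+\dots\Big).$$
The first term comes from two-body scattering, and was established by Dyson [Dys] and by Lieb and Yngvason [LY]. The second is the zero-point energy of the sound waves. Its upper bound is due to Yau and Yin [YY], and to Basti, Brooks, Cenatiempo, Olgiati and Schlein [BBCOS] for general potentials. The lower bound is due to Fournais and Solovej [FS]. A proof of the related depletion formula has recently been announced in [OAI].

This paper concerns the same question for repulsive three-body interactions. They are of interest because they can prevent an attractive gas from collapsing, as Triay and Visconti [TV2] recently proved with the local exclusion bounds of [TV1]. In the Physics literature, the corresponding quantum correction was computed at one-loop level by Bedaque, Bulgac and Rupak [BBR]. For a pure three-body potential it has order $\rho^5$, whereas the leading term has order $\rho^3$. It is therefore hidden behind the collisions of four and five particles, which contribute $\rho^4$ and $\rho^5$. Our main result identifies all of these terms, for every bounded repulsive potential of finite range.

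In the Mathematics literature, the leading term was obtained by Nam, Ricaud and Triay, in the Gross–Pitaevskii regime [NRT1] and in the thermodynamic limit [NRT2]. See [JV] for hard cores and [Vis] for combined two-body and three-body repulsion. It was predicted in [NRT3] that the next correction has relative size $\rho$. Brooks [Bro] proved this in the Gross–Pitaevskii regime, where the box has side of order $\rho^{-1}$. To our knowledge, only the leading term was known in the thermodynamic limit, and the Lee–Huang–Yang term had not been derived.

**Organisation of the paper.** Section 2 introduces the model and states Theorem 2. Section 3 deduces the theorem from Propositions 4 and 5. The first is proved in Sections 4 and 5, and the second in Section 6. Two a priori bounds are proved in Appendix A.

## 2. Mathematical model and main result

Let $\Lambda$ be a cubic torus, and let
$$H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<j<k}W(x_i,x_j,x_k)$$
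act on $L^2_{\rm s}(\Lambda^N)$.

**Assumption 1.** The function $W:(\mathbb R^3)^3\to[0,\infty)$ is bounded, is not zero almost everywhere, and is invariant under translations and permutations. It vanishes unless the three points lie within a distance $R_0$ of each other.

Let $e(\rho)$ be the limit of $|\Lambda|^{-1}\inf\operatorname{spec}H_N$ as $|\Lambda|\to\infty$ and $N/|\Lambda|\to\rho$. This limit exists, is convex, and does not depend on the boundary conditions [Rue].

On $\mathbb R^9$, let $f=\lim_{u\to\infty}e^{-uH_3}1$ be the zero-energy scattering solution, and put $\omega=1-f=(-\Delta)^{-1}(Wf)$. Define
$$\mathfrak b=\int_{\mathbb R^6}(Wf)(0,y,z)\,dy\,dz>0,\qquad \mathfrak d=\frac12\int_{\mathbb R^6}\omega(0,y,z)^2\,dy\,dz.$$
The first is the scattering hypervolume $b_{\mathcal M}$ of [NRT1].

To define the four-body and five-body constants, consider the Fock space operator
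$$\mathcal H_{\nu,h}=\bigoplus_NH_N+\nu\mathcal N-h\int_\Lambda(a_x+a_x^*)\,dx,\qquad E(\nu,h)=|\Lambda|^{-1}\inf\operatorname{spec}\mathcal H_{\nu,h}.$$
For $\nu>0$, analytic perturbation theory around the vacuum gives
$$E(\nu,\nu\sqrt z)=-\nu z+\tau_3z^3+\tau_4z^4+\tau_5z^5+\cdots.\tag{2.1}$$
The coefficient $\tau_j$ involves at most $j$ particles. It is a connected $j$-body scattering amplitude at zero momentum and energy $-\nu$ per particle. For example,
$$6\tau_3=|\Lambda|^{-1}\big\langle1,\big(W-W(H_3+3\nu)^{-1}W\big)1\big\rangle,$$
which tends to $\mathfrak b$ when $|\Lambda|\to\infty$ and then $\nu\to0$. We set
$$g_4=\lim_{\nu\downarrow0}\lim_{|\Lambda|\to\infty}\tau_4,\qquad g_5=\lim_{\nu\downarrow0}\lim_{|\Lambda|\to\infty}\Big(\tau_5+\frac{9\tau_3^2}{\nu}\Big).\tag{2.2}$$
The added term removes the pole produced by two successive three-body collisions.

**Theorem 2 (Lee–Huang–Yang formula).** *Let $W$ satisfy Assumption 1. Then the limits (2.2) exist and are finite, and there is a universal $\varepsilon>0$ such that, as $\rho\to0$,*
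$$e(\rho)=\frac{\mathfrak b}6\rho^3+g_4\rho^4+\Big(g_5-\frac{\mathfrak b\mathfrak d}2\Big)\rho^5+\frac{2\sqrt2}{15\pi^2}\,\mathfrak b^{5/2}\rho^5+O(\rho^{5+\varepsilon}).\tag{2.3}$$

We make three comments.

1. The first three terms of (2.3) are defined by scattering problems with at most five particles. The fourth is the collective term. It equals $\frac{2\sqrt2}{15\pi^2}(\rho e_0'')^{5/2}$ with $e_0=\mathfrak b\rho^3/6$. The same expression with $e_0=4\pi a\rho^2$ is the usual Lee–Huang–Yang term.
2. No smallness, smoothness or soft-core condition on $W$ is required. We have not tried to optimise $\varepsilon$.
3. We do not treat hard cores or an additional pair potential, and we do not prove condensation at $h=0$. Nor do we compare (2.2) with the formula obtained in [Bro].

The proof adds to the Hamiltonian the mass term $M\int(a_x^*-s)(a_x-s)$, where $s=\langle a_x\rangle$. The derivative of the energy in $M$ is the depletion $\langle a_x^*a_x\rangle-s^2$. The main point is that the depletion is needed to leading order only. For $M\gg\rho^2$, crude Taylor bounds and polynomial interpolation recover the higher orders from the leading one, so the five-body problem never has to be solved. For $M\lesssim\rho^2$ we have no expansion, and we use the equations of motion of the ground state together with its positivity.

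Several ingredients are classical. The source $h$ is Bogoliubov's device of quasi-averages. Following an effective potential as a mass is removed is the idea behind flow equations such as [Wet]. The combination of a susceptibility bound with a double commutator comes from infrared bounds [DLS], and Section 6 uses a truncated form of Ruelle's algebraic method [Rue].

## 3. Proof of Theorem 2

Constants $C,c>0$ depend only on $W$ and on fixed indices. The torus is always taken large after the small parameter, $t$ or $m$, has been fixed. The required size stays bounded when that parameter stays away from zero. For real $g$ we write $a(g)=\int g\,a_x$ and $\mathcal N(g)=\int g\,a_x^*a_x$.

### 3.1. Local exclusion and the two main estimates

We start from a local exclusion bound in the spirit of [LPS, TV1, TV2].

**Lemma 3 (Local exclusion).** *Let $\ell\ge C$, and let $\theta>0$ vary by at most a factor $2$ on every cube of side $2\ell$. Then*
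$$\sum_i\nabla_i^*\theta(x_i)\nabla_i+\sum_{i<j<k}\tfrac{\theta(x_i)+\theta(x_j)+\theta(x_k)}3W(x_i,x_j,x_k)\ge c\ell^{-6}\Big(\mathcal N(\theta)-C\ell^{-3}\int\theta\Big).$$

In particular, for all small $t$,
$$\mathcal H_{0,0}\ge2t^2\mathcal N-Ct^3|\Lambda|.\tag{3.1}$$
Thus, for $\nu\ge-c$ and $h>0$, the operator $\mathcal H_{\nu,h}$ has compact resolvent. Its semigroup improves positivity, so its ground state $\Psi$ is unique, positive and translation invariant. With $\langle\cdot\rangle$ the expectation in $\Psi$, set
$$s=\langle a_x\rangle,\qquad\varrho=\langle a_x^*a_x\rangle,\qquad n=\varrho-s^2.$$
Then $\partial_hE=-2s$ and $\partial_\nu E=\varrho$. For $0\le B\le A$, define
$$\mathcal B(A,B)=\frac12\int_{\mathbb R^3}\Big(\sqrt{(p^2+A)^2-B^2}-p^2-A+\frac{B^2}{2p^2}\Big)\frac{dp}{(2\pi)^3}.$$
This function is homogeneous of degree $5/2$, its first derivatives are locally $\frac12$-Hölder, and $\mathcal B(B,B)=\frac{2\sqrt2}{15\pi^2}B^{5/2}$. We fix $\delta_0=10^{-6}$ and $\kappa=1/4000$.

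**Proposition 4 (Quantum depletion).** *Let $0<\delta\le\delta_0$, and let $t$ be small enough, depending on $\delta$. Assume*
$$|\nu|\le t^2,\qquad0<h\le t^{5/2},\tag{3.2}$$
*and put $\vartheta=t^{5/2}/h$.*

*(a) If $\vartheta\le t^{-\delta}$ or $\nu\le-t^{2+\delta}$, then $n\le t^{3-36\delta}(\vartheta^{1/2}+t^2\vartheta)$.*

*(b) If $\vartheta\le t^{-\delta_0}$, then $A=\nu+\frac32\mathfrak bs^4$ and $B=\mathfrak bs^4$ satisfy $A>B$, and*
$$|A-B-h/s|\le t^{5/2},\qquad|n-\mathfrak ds^6-\partial_A\mathcal B(A,B)|\le t^{3+\kappa}.$$

**Proposition 5 (Crude Taylor bounds).** *Let $0<z\le m\le1$, $\nu=m^2$ and $h=\nu\sqrt z$. For every $q$, each of $s/\sqrt z$ and $\varrho/z$ has an expansion*
$$1+\sum_{j=1}^{q-1}c_j(z/m)^j+O_q\big((z/m)^q\big).$$
*The coefficients $c_j=c_j(m,\Lambda)$ satisfy $|c_j|\le C_j$ and converge as $|\Lambda|\to\infty$.*

In the rest of this section, $\delta=10^{-7}$.

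### 3.2. Proof of Theorem 2: large masses

For $\nu=m^2>0$, define the effective potential
$$\Gamma(\nu,r)=\sup_{h\ge0}\big(E(\nu,h)+2h\sqrt r\big)-\nu r.$$
Since $E$ is concave and analytic in $h$, the supremum is attained at the unique $h$ for which $s^2=r$. Hence $\partial_\nu\Gamma=n$. Put
$$\widetilde\Gamma=\Gamma-\mathfrak d\nu r^3-\mathcal B\big(\nu+\tfrac32\mathfrak br^2,\mathfrak br^2\big),\qquad R=\partial_\nu\widetilde\Gamma.$$
The $\mathcal B$ term is $m^5$ times an analytic function of $(r/m)^2$ that vanishes like $(r/m)^4$. By (2.1), the Taylor series of $\widetilde\Gamma$ therefore begins with $\sum_{j=3}^5\gamma_jr^j$, where
$$\gamma_3=\tau_3-\mathfrak d\nu,\qquad\gamma_4=\tau_4+O(m),\qquad\gamma_5=\tau_5+9\tau_3^2/\nu.$$

Proposition 5 expands $r/m$ in powers of $z/m$, with leading coefficient $1$ and uniformly bounded coefficients and remainder. Inverting this expansion gives, for $r\le cm$,
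$$R(\nu,r)=\sum_{j<q}R_j(\nu)r^j+O\big(m(r/m)^q\big).$$
Take $q=3/\delta$ and $r_m=m^{1+\delta}$. On $[r_m/2,r_m]$ the remainder is $O(m^4)$ and $h\asymp m^{5/2+\delta/2}$. Proposition 4(b) with $t=m$ gives $|R|\le m^{3+\kappa}$ on that interval, provided $m\le m_1$ for a fixed small $m_1$. All norms on polynomials of degree less than $q$ are equivalent, so $|R_j|\le Cm^{3+\kappa}r_m^{-j}$. Since $6\delta\le\kappa/2$, this implies
$$|\partial_\nu\gamma_j|=|R_j|\le Cm^{3-j+\kappa/2}\quad(3\le j\le5),\qquad\Big|R-\sum_{j=3}^5R_jr^j\Big|\le\frac{Cr^6}{m^3}\quad(r\le r_m).$$

The first bound is integrable at zero against $d\nu=2m\,dm$. Together with the convergence in Proposition 5, it proves that the limits (2.2) exist. We integrate the second bound from $m$ to $m_1$, where the Taylor remainder of $\widetilde\Gamma$ is $O(r^6)$ by Proposition 5. With $\mathcal P(r)=\frac{\mathfrak b}6r^3+g_4r^4+g_5r^5$, we obtain
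$$\widetilde\Gamma(m^2,r)=\mathcal P(r)+O\big(m^{5+\kappa/2}+r^6/m\big),\qquad r\le m^{1+\delta}.\tag{3.3}$$

### 3.3. Proof of Theorem 2: small masses

Fix a small chemical potential $\mu=t^2$, and define
$$F(M)=\min_{y\in\mathbb R}\frac1{|\Lambda|}\inf\operatorname{spec}\Big(\mathcal H_{-\mu,0}+M\int(a_x^*-y)(a_x-y)\,dx\Big).$$
This function is concave and nondecreasing, and $F(0)=E(-\mu,0)$. For $M>0$, a minimiser has $y=s$, and we may assume $s\ge0$. The minimising state is a ground state with $\nu=M-\mu$ and $h=Ms$. Its depletion $n(M)$ equals $F'(M)$ for almost every $M$.

A coherent trial state gives $F\le-ct^3$. By (3.1) and $\mathcal H_{0,0}\ge0$, the minimising state thus has $ct\le\varrho\le Ct$.

We also need a lower bound on $s$. Use as a trial state the ground state with $(\nu,h)=(-\mu,t^{11/2})$. Its depletion is at most $t^{5/4}$ by Proposition 4(a), and its expectation of $|\Lambda|^{-1}\mathcal H_{-\mu,0}$ is at most $F(0)+Ct^6$. Therefore
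$$Mn(M)\le F(M)-F(0)\le Ct^6+Mt^{5/4}.$$
It follows that $s^2=\varrho-n\asymp t$ for all $M\ge t^{9/2}$.

For $t^{9/2}\le M\le t^{2+2\delta}$ we now have $\nu\le-t^2/2$ and $1\le\vartheta\le Ct^2/M$. Proposition 4(a), with $\delta/72$ in place of $\delta$, gives
$$n(M)\le Ct^{-\delta/2}\big(t^4M^{-1/2}+t^7/M\big).$$
For $M\le t^{9/2}$ we use $n\le Ct$. Integration yields
$$F(t^{2+2\delta})-F(0)\le Ct^{5+\delta/2}.\tag{3.4}$$

### 3.4. Proof of Theorem 2: intermediate masses and conclusion

Put $m=t^{1-\delta}$, $M_0=m^2+\mu$ and $r_0=(2\mu/\mathfrak b)^{1/2}$. For $t^{2+2\delta}\le M\le M_0$, Proposition 4(b) applies with $m$ in place of $t$. Since $h/s=M$, its first estimate gives $|\frac12\mathfrak bs^4-\mu|\le m^{5/2}$, and hence $|s^2-r_0|\le t^{4/3}$. Its second estimate then gives
$$n(M)=\mathfrak dr_0^3+\partial_A\mathcal B(M+2\mu,2\mu)+O(m^{3+\kappa}).\tag{3.5}$$

By definition, $F(M_0)=\min_r(\Gamma(m^2,r)-\mu r)$, and we have just located the minimiser within $t^{4/3}$ of $r_0$. The minimiser of $\mathcal P(r)-\mu r$ on a fixed small interval $[0,c]$ is $r_0+O(t^2)$. Moreover, $\partial_r(\Gamma-\widetilde\Gamma)=O(m^4)$. Hence (3.3) implies
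$$F(M_0)=\min_{[0,c]}(\mathcal P(r)-\mu r)+\mathfrak d(M_0-\mu)r_0^3+\mathcal B(M_0+2\mu,2\mu)+O(t^{5+\delta}).$$
Subtracting the integral of (3.5) and using (3.4), we find
$$E(-\mu,0)=\min_{[0,c]}(\mathcal P(r)-\mu r)-\mathfrak d\mu r_0^3+\mathcal B(2\mu,2\mu)+O(t^{5+\delta/2}).$$

Let $\mathcal Q$ be the polynomial in (2.3). Letting $|\Lambda|\to\infty$, the last formula becomes
$$\inf_{r\ge0}(e(r)-\mu r)=\min_{[0,c]}(\mathcal Q(r)-\mu r)+O(\mu^{5/2+\delta/4}).$$
The choice $\mu=\mathcal Q'(\rho)$ gives the lower bound in (2.3). For the upper bound, take for $\mu$ a subgradient of $e$ at $\rho$, which satisfies $0<\mu\le e(2\rho)/\rho\le C\rho^2$. This proves Theorem 2 with $\varepsilon=\delta/2$. ∎

## 4. Removal of the short-range correlations

Throughout Sections 4 and 5 we assume (3.2) and use the notation
$$L=\mathcal H_{\nu,h}-|\Lambda|E\ge0,\quad T_u=e^{-uL},\quad b=a_0-s,\quad\beta=(n+t^3)^{1/2},\quad\sigma=t^{-5/6}.$$
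Thus $n=\|b\Psi\|^2$. We denote the heat kernel by $G_u$ and the total momentum by $\mathsf p$, and we write $\Xi_x=e^{-ix\cdot\mathsf p}\Xi$ for translates. The relation $x\prec y$, also written $x=O_\prec(y)$, means that $|x|\le C_\epsilon t^{-\epsilon}y$ for every $\epsilon>0$.

### 4.1. Tame vectors

Let $\mathcal A_l(\mathbf x)=a_{x_1}\cdots a_{x_l}$ and $U_x=\frac12\int W(x,y,z)a_y^*a_z^*a_za_y\,dy\,dz$. With $H_l$ acting on the variable $\mathbf x$,
$$[\mathcal A_l,L]=H_l\mathcal A_l+D_l,\qquad D_l=D_l'+D_l'',\tag{4.1}$$
where
$$D_l'=\sum_{i<j}\int W(x_i,x_j,w)a_w^*a_w\,dw\,\mathcal A_l,\qquad D_l''=\sum_i\big((U_{x_i}+\nu)\mathcal A_l-h\mathcal A_{l-1}(\mathbf x\setminus x_i)\big).$$
Duhamel's formula gives
$$\mathcal A_lT_v=T_ve^{-vH_l}\mathcal A_l-\int_0^vT_ue^{-uH_l}D_lT_{v-u}\,du.\tag{4.2}$$
The kernel of $e^{-uH_l}$ lies between $0$ and $\prod G_u$. In particular, the total weight of the $D_l'$ term at time $u$ is at most $C(1+u)^{-3/2}$, because two of the points must be within a distance $R_0$.

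The vector $a_xT_u\Xi$ solves a heat equation with generator $L-\Delta_x+U_x+\nu$ and source $hT_u\Xi$. Here $U_x$ is a nonnegative multiplication operator. Trotter's formula therefore gives the pointwise bound
$$|a_xT_u\Xi|\le CT_u\big(a(G_u(\cdot-x))+t^{1/2}\big)|\Xi|,\qquad u\le t^{-2}.\tag{4.3}$$

We call a family of vectors $\Xi$ *tame* if $\|\mathcal A_j(\mathbf x)\Xi\|\le C_jt^{j/2}$ for all $j\ge0$ and all $\mathbf x$.

**Lemma 6 (A priori bounds).** *For small $t$, the unit vectors in the range of $\mathbb 1(L\le t^2)$ are tame.*

The proof is in Appendix A. In particular, $s^2\le\varrho\le Ct$.

A *smeared field* is an operator $a(g)$ or $a^*(g)$ with $\|g\|_1\le C$ and $\|g\|_\infty\le Ct$, or a constant of size $O(t^{1/2})$, or a sum of a bounded number of these. Normal ordering and (4.3) show that tameness is preserved by $t^{-1/2}$ times a smeared field, by $t^{-1/2}a_x$, by $t^{-1}\mathcal N(g)$, and by $T_u$ for $u\le t^{-2}$.

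Let $\Xi$ be tame, and let $Q$ be a product of $j$ smeared fields, with $\mathcal N(g)$ counting as two. Then
$$\|Q\Xi\|\prec t^{j/2}\|\Xi\|+t^{100}.\tag{4.4}$$
Indeed, $\|Q\Xi\|^2\le\|\Xi\|^{2-1/i}\|(Q^*Q)^i\Xi\|^{1/i}\le C_it^j\|\Xi\|^{2-1/i}$ for every $i$. Consequently, for probability densities $g_i\le Ct$, and using (4.3) for the second term,
$$\Big(\int\prod_ig_i(y_i)\|\mathcal A_j(\mathbf y)\Xi\|^2d\mathbf y\Big)^{1/2}+\|\mathcal A_j(\mathbf x)T_\sigma\Xi\|\prec t^{j/2}\|\Xi\|+t^{50}.\tag{4.5}$$
Normal ordering also gives $\|D_l'\Xi\|\le Ct^{(l+1)/2}$ and $\|D_l''\Xi\|\le Ct^{l/2+1}$. Hence, by (4.2),
$$\|\mathcal A_lT_v\Xi-T_ve^{-vH_l}\mathcal A_l\Xi\|\le Ct^{l/2+1/6},\qquad v\le\sigma.\tag{4.6}$$

### 4.2. Bounds on creation operators

Define
$$\|\Xi\|_*=\sup_{0<u\le t^{-2}}(ut^2)^{3/4}\|e^{-u\mathsf p^2}\Xi\|.$$
This norm is monotone under pointwise domination. Since $\|e^{-u\mathsf p^2}\Xi\|^2=\int G_{2u}(x)\langle\Xi_x,\Xi\rangle\,dx$,
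$$|\langle\Xi_x,\Xi\rangle|\le\alpha^2+\gamma(x)\quad\Longrightarrow\quad\|\Xi\|_*^2\le\alpha^2+Ct^3\|\gamma\|_1.\tag{4.7}$$

**Lemma 7.** *Let $g_1,\dots,g_j$ be probability densities with $g_i\le q_i$ for $i\ge2$, and let the vectors $\Xi(\mathbf y)$ be tame. Then*
$$\Big\|\int\prod_ig_i(y_i)\,\mathcal A_j^*(\mathbf y)\Xi(\mathbf y)\,d\mathbf y\Big\|_*\le Ct^{j/2}+Ct^{3/2}\prod_{i\ge2}(t+q_i)^{1/2}.$$

*Proof.* Normal order the scalar product in (4.7). The term without contractions is $O(t^j)$. A term in which the indices $i\in I$ are contracted is at most $Ct^{j-|I|}$ times a product of $|I|$ convolutions evaluated at $x$. Each convolution has integral $1$, and the $i$-th is at most $q_i$ if $i\ge2$. We integrate one of them, choosing $i=1$ when $1\in I$, and bound the others pointwise. ∎

Call a real kernel $K(\mathbf y)$ *soft* if $|K|$ is dominated by a mixture, of bounded total mass, of products of probability densities bounded by $C\sigma^{-3/2}$. Put $\mathring{\mathcal A}(K)=\int K(\mathbf y)(\mathcal A_j(\mathbf y)-s^j)\,d\mathbf y$.

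**Lemma 8.** *If $K$ is soft and $\|K\|_1\le\lambda^2$ with $t\le\lambda\le C$, then*
$$\|\mathring{\mathcal A}(K)\Psi\|+\|\mathring{\mathcal A}(K)^*\Psi\|_*\prec\lambda t^{(j-1)/2}\beta,\qquad\|\mathring{\mathcal A}(K)^*\Psi\|\prec t^{(j-1)/2}(\beta+\sigma^{-3/4}).$$

*Proof.* Write $\mathcal A_j-s^j$ as a telescoping sum in which each term contains a factor $a_{y_i}-s$. The Cauchy–Schwarz inequality and (4.5) give the bound on $\mathring{\mathcal A}(K)\Psi$.

Now let $\Xi=\mathring{\mathcal A}(K)^*\Psi$. The uncontracted part of $\langle\Xi_x,\Xi\rangle$ is at most $\|\mathring{\mathcal A}(K)\Psi\|^2$. Since $\sigma^{-3/2}\le t$, the contracted part has supremum at most $Ct^{j-1}\sigma^{-3/2}$ and integral at most $Ct^{j-1}\lambda^2$. We conclude with (4.7). ∎

Set $\mathcal M_l=T_\sigma e^{-\sigma H_l}\mathcal A_l\Psi$. Lemma 8 and (4.5) give
$$\mathcal M_l=s^l(e^{-\sigma H_l}1)\Psi+\mathcal R_l,\qquad\|\mathcal A_j\mathcal R_l\|\prec t^{(j+l-1)/2}\beta.\tag{4.8}$$
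With $\varepsilon_1=t^{1/8}+t^{-1/2}\beta$, it follows from (4.6) that
$$\|\mathcal A_l\Psi-s^l(e^{-\sigma H_l}1)\Psi\|\prec t^{l/2}\varepsilon_1.\tag{4.9}$$

### 4.3. High momenta

Let $\eta=10^{-3}$ and $t\le k\le t^{1-\eta}$. Define
$$\varkappa=(t/k)^{1/2},\quad\chi=e^{-\mathsf p^2/k^2},\quad\psi=a(G_{k^{-2}}),\quad w=\psi-s,\quad\varphi=a(G_\sigma)-\psi.$$
Note that $w\Psi=\chi b\Psi$.

**Lemma 9.** *We have*
$$\|(1-\chi^2)^{1/2}b\Psi\|=\sqrt{\mathfrak d}\,s^3+O_\prec(\varkappa\beta).\tag{4.10}$$
*If $|\phi(p)|\le Ce^{-\sigma p^2}\min(1,|p|/k)$, then*
$$\|\phi(\mathsf p)b\Psi\|\prec\varkappa\beta.\tag{4.11}$$

*Proof.* Let $f_\sigma=e^{-\sigma H_3}1=f+O(\sigma^{-2})$. With $\Delta$ acting on all three variables, put
$$\omega_\sigma=\int_0^\sigma e^{u\Delta}(Wf_\sigma)\,du,\qquad\Omega=\frac{s^3}2\int\omega_\sigma(0,y,z)a_y^*a_z^*\Psi\,dy\,dz.$$
We show that $b\Psi$ is close to $-\Omega$ at momenta much larger than $t$.

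**Step 1: The equation.** Let $J=U_0a_0$. By (4.1),
$$(L+\mathsf p^2+\nu)a_0\Psi=h\Psi-J\Psi.\tag{4.12}$$
Insert (4.2) and (4.8) into $J\Psi=\frac12\int Wa_y^*a_z^*\mathcal A_3\Psi$, and compute $L\Omega$ from the adjoint of (4.1). The terms $\frac12s^3\int Wf_\sigma a_y^*a_z^*\Psi$ cancel. Up to a multiple of $\Psi$, we get
$$(L+\mathsf p^2)(b\Psi+\Omega)=-\nu b\Psi-\mathcal E_1-\mathcal E_2+\mathcal E_3+\mathcal E_4.$$
Here, with all three-point kernels evaluated at $(0,y,z)$,
$$\mathcal E_1=\tfrac12\int Wa_y^*a_z^*\mathcal R_3,\qquad\mathcal E_2=\tfrac12s^3\mathring{\mathcal A}\big(e^{\sigma\Delta}(Wf_\sigma)\big)^*\Psi,$$
$$\mathcal E_3=\tfrac12\int_0^\sigma du\int Wa_y^*a_z^*T_ue^{-uH_3}D_3\Psi,\qquad\mathcal E_4=\tfrac12s^3\int\omega_\sigma D_2^*(y,z)\Psi.$$

**Step 2: The errors.** We claim that each of the five terms has $\|\cdot\|_*\prec t^2\beta$. For $\nu b\Psi$ this is clear. For $\mathcal E_1$ it follows from Lemma 7 and (4.8), and for $\mathcal E_2$ from Lemma 8.

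In $\mathcal E_3$, bound $e^{-uH_3}$ by the free kernel and fix its three Gaussian increments. Every creation operator is then confined to a ball of fixed radius. Move the creation operators of $D_3$ through $T_u$ with the adjoint of (4.3). Each is either convolved with $G_u$ or replaced by $t^{1/2}$.

In $\mathcal E_4$, the kernel $e^{u\Delta}(Wf_\sigma)(0,\cdot,\cdot)$ is dominated by a bounded mixture of products of two densities, each at most $C(1+u)^{-3/2}$. Restrict to unit cubes one of the variables $y,z$ that appears in the factor $W$ of $D_2^*$, and give it the label $1$ in Lemma 7. The other variables of that factor are then confined to balls of fixed radius.

Thus $\mathcal E_3$ and $\mathcal E_4$ are dominated by integrals over $u\in[0,\sigma]$ of mixtures of the vectors in Lemma 7. All $q_i$ are bounded, and the remaining data are as follows, up to constants.

| Term of $D$ | $j$ | Weight at time $u$ | Smallest $q_i$, $i\ge2$ | Bound after integration |
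|---|---|---|---|---|
| $D'$ | 3 | $t^2(1+u)^{-3/2}$ | $1$ | $t^{7/2}$ |
| $U$ | 4 | $t^{5/2}$ | $(1+u)^{-3/2}$ | $t^{9/2}\sigma+t^4\sigma^{1/4}$ |
| $\nu$, $h$ | 2 | $t^{7/2}$ | $1$ | $t^{9/2}\sigma$ |

Replacing a creation operator by $t^{1/2}$ does not worsen these bounds. They are all $O(t^{7/2})$, which proves the claim. Since $L\ge0$ commutes with $\mathsf p$, a sum over dyadic momentum shells now gives
$$\|\mathbb 1(|\mathsf p|\ge k')(b\Psi+\Omega)\|\prec(t/k')^{1/2}\beta,\qquad k'\ge t.\tag{4.13}$$

**Step 3: The main term.** For $v\in\{0,\sigma\}$, let $K=(e^{v\Delta_x}\omega_\sigma)(0,\cdot,\cdot)$. Normal ordering gives
$$\|e^{-v\mathsf p^2}\Omega\|^2=\tfrac12s^6\|K\|_2^2+O\Big(t^4\Big\|\int K\,dz\Big\|_2^2+t^5\|K\|_1^2\Big).$$
The error is $O(t^4\sigma^{1/2}+t^5\sigma^2)=O(t^{10/3})$. By Plancherel's theorem,
$$\|e^{v\Delta_x}e^{u\Delta}(Wf_\sigma)\|_{L^2(dy\,dz)}\le C(1+u)^{-3/4}(1+u+v)^{-3/4}.$$
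Hence $\|K\|_2=\sqrt{2\mathfrak d}+O(\sigma^{-1/2})$ for $v=0$, and $\|K\|_2=O(\sigma^{-1/2})$ for $v=\sigma$. We conclude that
$$\|\Omega\|=\sqrt{\mathfrak d}\,s^3+O(t^{5/3}),\qquad\|e^{-\sigma\mathsf p^2}\Omega\|=O(t^{5/3}).$$
Finally, (4.13) and $\|b\Psi+\Omega\|\le C\beta$ imply $\|\min(1,|\mathsf p|/k)(b\Psi+\Omega)\|\prec\varkappa\beta$, by another dyadic sum. Both assertions follow. ∎

### 4.4. The effective nonlinearity

A *slow field* is a smeared field whose test functions are translates of $G_v$ with $\frac12\le k^2v\le2$.

**Lemma 10.** *If $Q$ is a product of $l\ge1$ slow fields, then $\|L^{1/2}Q\Psi\|^2\le Ck^5t^{l-1}$.*

*Proof.* We have $\|L^{1/2}Q\Psi\|^2+\|L^{1/2}Q^*\Psi\|^2=\langle[Q^*,[L,Q]]\rangle$. Assign the size $t^{1/2}$ to each field. By (4.1), the inner commutator replaces one field by terms of size at most $Ck^2t^{1/2}$. The outer commutator removes two fields and inserts a test function bounded by $Ck^3$. The resulting size is $Ck^5t^{l-1}$.

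Every contraction produced by normal ordering involves a test function bounded by $Ck^3$, and so multiplies the size by at most $Ck^3/t\le1$. By Lemma 6, the expectation of a normally ordered term is bounded by its size. ∎

Let $P=\mathbb 1(L\le t^{2-10\eta})$.

**Lemma 11.** *For $(\mathcal O,j,l)=(J,2,3)$ or $(J^*,3,2)$,*
$$P\chi\mathcal O\Psi=\frac{\mathfrak b}2P\chi\big((\psi^*)^j\psi^l+js^4\varphi^*\big)\Psi+O(t^{7/2})\Psi+O_\prec(\varkappa t^2\beta).$$

*Proof.* We pair with $\Theta=\chi\Theta_0$, where $\Theta_0\in\operatorname{Ran}P$ is a unit vector that is either $\Psi$ or orthogonal to $\Psi$. Write $\Theta=T_\sigma\Theta'$, so that $\|\Theta-\Theta'\|\le C\sigma t^{2-10\eta}$.

By Lemma 6, these vectors are tame with $t^{1-5\eta}$ in place of $t$. In each estimate below, this and the bound $\|\chi\,\cdot\|\le(k/t)^{3/2}\|\cdot\|_*$ cost at most a factor $t^{-20\eta}$. We omit that factor in Steps 1 and 2. The errors there are $O_\prec(t^{2+1/8}\beta)$, so they remain acceptable when it is restored.

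**Step 1: Collisions with further particles.** If $\Theta\perp\Psi$ and $i\le4$, then (4.6) and the last bound of Lemma 8 give
$$\langle\mathcal A_i(\mathbf y)\Theta,\Psi\rangle=\big\langle\Theta',\mathring{\mathcal A}(e^{-\sigma H_i}(\mathbf y,\cdot))^*\Psi\big\rangle+O(t^{i/2+1/6})=O_\prec(t^{i/2}\varepsilon_1).\tag{4.14}$$

Start from $\langle\Theta,\mathcal O\Psi\rangle=\frac12\int W\langle\mathcal A_j\Theta,\mathcal A_l\Psi\rangle$. Apply (4.2) first to $\mathcal A_l\Psi$, and then to $\mathcal A_jT_\sigma\Theta'$ in the resulting main term. After moving creation operators to the other side, tameness bounds the $D''$ terms by $C\sigma t^{9/2}=Ct^{7/2+1/6}$. The $D'$ terms are integrals, of bounded total weight, of
$$\langle a_xT_u\mathcal A_j\Theta,\mathcal A_{l+1}\Psi\rangle\qquad\text{and}\qquad\langle\mathcal A_{j+1}T_{\sigma-u}\Theta',a_xT_u\mathcal M_l\rangle.$$
If $\Theta=\Psi$, these are $O(t^{7/2})$. This accounts for the multiple of $\Psi$ in the statement.

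Now let $\Theta\perp\Psi$. Replace the right-hand vectors by multiples of $\Psi$, using (4.9) in the first expression and (4.8) in the second. In the first, also replace $a_xT_u$ by $T_ua(G_u(\cdot-x))$, using (4.6). Then (4.14) applies, and both expressions are $O_\prec(t^{7/2}\varepsilon_1)=O_\prec(t^{2+1/8}\beta)$. We are left with
$$\tfrac12\int W\big\langle e^{-\sigma H_j}\mathcal A_j\Theta',T_\sigma\mathcal M_l\big\rangle.\tag{4.15}$$

**Step 2: Factorisation.** For $i\in\{2,3\}$ and $|\mathbf x|\le C$, write
$$e^{-\sigma H_i}(\mathbf x,\cdot)=(e^{-\sigma H_i}1)(\mathbf x)\,G_\sigma^{\otimes i}+K.$$
The kernel $K$ is soft and has integral zero. Moreover, $\|K\|_1\le Ct^{1/3}$. Indeed, switching off $W$ after the time $v=t^{-1/6}$ costs $Cv^{-2}$ in $L^1$, and recentring the remaining free kernel costs $C(v/\sigma)^{1/2}$.

By Lemma 8 with $\lambda=Ct^{1/6}$, and by (4.8), we may drop $K$ first on the left and then on the right of (4.15), at the cost $O_\prec(t^{2+1/6}\beta)$. Since $\int Wf_\sigma=\mathfrak b+O(t^{5/3})$, the main term becomes
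$$\tfrac{\mathfrak b}2\big\langle\Theta',a^*(G_\sigma)^jT_{2\sigma}a(G_\sigma)^l\Psi\big\rangle.$$
Replacing $\Theta'$ by $\Theta$ costs $C\sigma t^{9/2}$.

**Step 3: Passage to slow fields.** By (4.11), $\|\varphi\Psi\|\prec\varkappa\beta$. By Lemma 10, $\|(1-T_{2\sigma})\psi^l\Psi\|^2\le C\sigma k^5t^{l-1}$. Hence (4.4) allows us to replace $T_{2\sigma}a(G_\sigma)^l\Psi$ by $\psi^l\Psi$, at the cost $O_\prec(\varkappa t^2\beta)$.

Expand $(a^*(G_\sigma)^j-(\psi^*)^j)\psi^l\Psi$ in the centred fields $\varphi^*,w^*,w$. The linear term is $js^4\varphi^*\Psi$. Every other term $\Xi$ contains at least two centred fields, one of which is $\varphi^*$. We normal order $\langle\Xi_x,\Xi\rangle$ and use (4.4).

* The term without contractions is $O_\prec(\varkappa^2t^4\beta^2)$, since both vectors contain $\varphi\Psi$.
* The terms with one contraction have integral $O_\prec(t^3\beta^2)$, since both vectors retain a centred annihilation operator.
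* The other terms have integral $O(t^3\sigma^{-3/2})$.

Therefore $\|\chi\Xi\|^2\prec\varkappa^2t^4\beta^2+k^3t^3(\beta^2+t^{5/4})\prec\varkappa^2t^4\beta^2$. ∎

## 5. Quantum depletion: proof of Proposition 4

Write $a(g)=X(g)+iY(g)$ with $X(g)$ and $Y(g)$ symmetric. Let $X=X(G_{k^{-2}})$. All translates of $X$ commute, and $\nabla X$ denotes the derivative with respect to the translation. The letter $Y$ stands for any translate of $Y(G_v)$ with $\frac12\le k^2v\le2$.

Let $s_*\le Ct^{1/2}$ be the unique positive root of $\nu y-h+\frac{\mathfrak b}2y^5$, and put $\xi=X-s_*$.

**Step 1: Consequences of positivity.** Let $|\zeta(x)|\le1$. The energy of a vector $\Theta$ with the complex source $h\zeta(x)$ is at least the energy of $|\Theta|$ with the source $h$. Hence
$$L\ge h\int\big((\zeta-1)a_x+(\bar\zeta-1)a_x^*\big)\,dx.$$
Take $\zeta=1-G_{k^{-2}}/\|G_{k^{-2}}\|_\infty$, and then $\zeta=1-i\theta-\theta^2$ with $\theta$ real and $|\theta|\le1$. This gives
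$$X\ge-Ck^3L/h,\qquad2hY(\theta)\le L+2hX(\theta^2).\tag{5.1}$$

Let $Y=Y(g)$. Its odd moments vanish because $\Psi$ is real. Test the second inequality, with $\theta=\lambda g$, on $(1+\alpha Y)\Psi$. To second order in $(\alpha,\lambda)$, Lemma 10 gives $4h\lambda\alpha\langle Y^2\rangle\le C\alpha^2k^5+C\lambda^2hsk^3$. Thus
$$\|Y\Psi\|^2\le Ck^4(s/h)^{1/2}\le Ck^4t^{-1}\vartheta^{1/2}.\tag{5.2}$$

We also have
$$L+\mathsf p^2+U_0+\nu\ge0.\tag{5.3}$$
To see this, consider $L-\Delta_x+U_x+\nu$ on Fock-space-valued functions of $x$. It has a nonnegative ground state, and it maps the positive function $a_x\Psi$ to $h\Psi>0$. Its lowest eigenvalue is therefore positive. Testing on the function $x\mapsto\Theta_x$ gives (5.3).

**Step 2: An energy inequality for $X$.** Define
$$\Upsilon=(\mathsf p^2+\nu)\psi\Psi-h\Psi+\tfrac{\mathfrak b}2\chi\big((\psi^*)^2\psi^3+2s^4\varphi^*\big)\Psi.$$
By (4.12) and Lemma 11,
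$$P\Upsilon=-PL\psi\Psi+O(t^{7/2})\Psi+O_\prec(\varkappa t^2\beta).$$
Lemma 10 gives $\|L^{1/2}\psi\Psi\|\le Ck^{5/2}$ and $\|L^{1/2}\Upsilon\|\le Ck^{9/2}$. Since $1-P\le L/k^2$, every vector $\Theta$ satisfies
$$|\langle\Theta,\Upsilon\rangle|\prec k^{5/2}\|L^{1/2}\Theta\|+t^{7/2}|\langle\Theta,\Psi\rangle|+\varkappa t^2\beta\|\Theta\|.\tag{5.4}$$

We next express $\Upsilon$ through $X$. We use $\psi^*=\psi-2iY$ and $\psi=X+iY$, together with three facts.

* By (4.11), $\chi\varphi^*\Psi=2i\big(Y(G_{2k^{-2}})-Y(G_{\sigma+k^{-2}})\big)\Psi+O_\prec(\varkappa\beta)$.
* By the Leibniz rule, (4.4) and (4.11), $\|(1-\chi)\psi^5\Psi\|\le k^{-1}\|\mathsf p\psi^5\Psi\|\prec\varkappa t^2\beta$.
* We have $\mathsf p^2Y(G_{k^{-2}})\Psi=\mathsf p^2\chi^{1/2}Y(G_{k^{-2}/2})\Psi$, and $\mathsf p^2\chi^{1/2}$ is a superposition of translations of total weight $Ck^2$.

Commuting two slow fields in a quintic term costs only $O(k^3t^{3/2})$. Therefore
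$$\Upsilon=\big(\mathsf p^2X+\nu X-h+\tfrac{\mathfrak b}2X^5\big)\Psi+k^2\Upsilon'+O_\prec(\varkappa t^2\beta).$$
Here $\Upsilon'$ is a superposition, of bounded total weight, of vectors $\widetilde QY\Psi$, where $\widetilde Q$ is a product of at most four factors of the form $t^{-1/2}$ times a slow field.

The definition of $s_*$ gives the factorisation
$$\nu X-h+\tfrac{\mathfrak b}2X^5=\xi\Big(\frac h{s_*}+\frac{\mathfrak b}2\big(X^4+s_*^2X^2+s_*X^3+s_*^3X\big)\Big).$$
Take $\Theta=\xi^{2j-1}\Psi$ in (5.4), with $j\in\{1,2\}$. The two terms with odd powers of $X$ are at least $-Ck^8t^{j+1/2}/h$. This follows from Lemma 10 and the first inequality of (5.1), tested on $X\xi^j\Psi$ and on $\xi^j\Psi$. We obtain
$$\begin{aligned}\big\langle\xi^{2j-2}|\nabla X|^2\big\rangle+\frac h{s_*}\langle\xi^{2j}\rangle+\langle\xi^{2j}X^4\rangle\prec{}&k^{5/2}\|L^{1/2}\xi^{2j-1}\Psi\|+t^{7/2}|\langle\xi^{2j-1}\rangle|+\varkappa t^2\beta\|\xi^{2j-1}\Psi\|\\&+k^2\sup|\langle\xi^{2j-1}\Psi,\widetilde QY\Psi\rangle|+k^8t^{j-2}\vartheta.\end{aligned}\tag{5.5}$$

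**Step 3: Proof of (a).** When $h$ is small, (5.5) does not exclude regions where $X$ is close to zero. To exclude them, test (5.3) on $\Theta=T_\sigma\xi\Psi$. Lemma 10 gives
$$\|\Theta\|^2\ge\langle\xi^2\rangle-C\sigma k^5,\qquad\langle\Theta,(L+\mathsf p^2)\Theta\rangle\le Ck^5+\langle|\nabla X|^2\rangle.$$
We use (4.3), whose proof gives the constant $h\sigma$ in place of $t^{1/2}$ when $u=\sigma$. This yields
$$\langle\Theta,U_0\Theta\rangle\le C\sup_{|y'|,|z'|\le R_0}\int G_\sigma(y-y')G_\sigma(z-z')\|a_ya_z\xi\Psi\|^2\,dy\,dz+Ct^5.$$
By (4.10), $\|(a_y-\psi)\Psi\|\prec t^{3/2}+\varkappa\beta+k|y|\beta$, and $k\sqrt\sigma\le\varkappa$. Commute $\xi$ to the left, and replace $a_ya_z$ first by $\psi^2$ and then by $X^2$, using (4.4) and (4.5). For $\nu\le0$, the result is
$$-\nu\langle\xi^2\rangle\prec\langle|\nabla X|^2\rangle+\langle\xi^2X^4\rangle+k^5+t^2\big(\varkappa^2\beta^2+\|Y\Psi\|^2\big).\tag{5.6}$$

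Put $Z^2=t^3(\vartheta^{1/2}+t^2\vartheta)$. Under either hypothesis of (a), one of $h/s_*$ and $-\nu$ is at least $ct^{2+\delta}$. So (5.5) with $j=1$, together with (5.6) and (5.2), gives
$$\|\xi\Psi\|\prec t^{-\delta}\big((k/t)^4Z+\varkappa\beta\big).$$
On the other hand, (4.10) implies $\beta\prec t^{3/2}+\|\xi\Psi\|+\|Y\Psi\|+\varkappa\beta$. Choose $k=t^{1-4\delta}$. Then $\varkappa=t^{2\delta}$, and the terms containing $\beta$ on the right can be absorbed. Since $|s-s_*|=|\langle\xi\rangle|$, we conclude that
$$\beta+|s-s_*|\le t^{-18\delta}Z.\tag{5.7}$$
This proves (a).

**Step 4: Fourth moments.** From now on $\delta=\delta_0$, $\vartheta\le t^{-\delta}$ and $k=t^{1-\eta}$. By (5.7) and the commutation relations,
$$\beta+|s-s_*|\le t^{3/2-19\delta},\qquad\|\xi\Psi\|+\|Y\Psi\|\le t^{3/2-2\eta}.$$
By (4.4), $\|\xi^2\Psi\|\prec t^{2-2\eta}$. To linearise the equations, we must improve this exponent beyond $2$.

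Test the second inequality of (5.1), with $\theta=t^{-2}g$, on $(t^{1/2}Y+Y^2)\Psi$. The expectation of $Y$ in this vector is $2t^{1/2}\langle Y^4\rangle$. Lemma 10 and (4.4) give
$$\langle Y^4\rangle\prec k^5\vartheta+t^{-1}k^3\|Y\Psi\|^2\prec t^{5-8\eta}.$$
Hence
$$\|\xi Y\Psi\|^2\le\|\xi^2\Psi\|\|Y^2\Psi\|+Ck^3\|\xi\Psi\|\|Y\Psi\|\prec t^{9/2-6\eta},$$
and therefore
$$k^2|\langle\xi^3\Psi,\widetilde QY\Psi\rangle|\prec k^2\|\xi^2\Psi\|\big(\|\xi Y\Psi\|+k^3\big)\prec t^{6+1/5}.$$

We also need to improve Lemma 10 for $Q=\xi^3$. Every term of the double commutator retains a factor $\xi$. Move one such factor to the far right; each commutator along the way gains $k^3/t$. After normal ordering the other factors, we are left with integrals of $\langle\mathcal A_i\Psi,\mathcal A_l\xi\Psi\rangle$. By (4.9) and (4.4), $\|\mathcal A_l\xi\Psi\|\prec t^{(l+1)/2+1/8}$. Thus $\|L^{1/2}\xi^3\Psi\|^2\prec k^5t^{2+1/8}$.

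Now (5.5) with $j=2$ reads
$$t^{2+\delta}\|\xi^2\Psi\|^2\prec t^{6+1/20}+\varkappa t^{5/2}\beta\|\xi^2\Psi\|,$$
so $\|\xi^2\Psi\|\prec t^{2+\eta/2-20\delta}$. Since $w=\xi+iY+s_*-s$, it follows that
$$\|w_1w_2\Psi\|\prec t^{2+\eta/2-20\delta},\qquad w_1,w_2\in\{w,w^*\}.\tag{5.8}$$

**Step 5: Proof of (b).** The equation for $s_*$ gives $s_*\ge ch/t^2\ge ct^{1/2+\delta}$. Together with the bound on $|s-s_*|$, this implies
$$A-B=\nu+\tfrac12\mathfrak bs^4=h/s+O(t^{3-21\delta}).$$
This proves the first estimate in (b), and shows that $A-B\ge ct^{2+\delta}$.

Let $\Pi=P-|\Psi\rangle\langle\Psi|$. We insert Lemma 11 into (4.12) and into the equation
$$(-L+\mathsf p^2+\nu)\psi^*\Psi=h\Psi-\chi J^*\Psi,$$
which follows from the adjoint of (4.1). By (5.8) and (4.4), all terms that are nonlinear in $w,w^*$ can be dropped. Moreover, $\chi w\Psi=w\Psi+O_\prec(\varkappa\beta)$ by (4.11), and
$$\chi(w^*+\varphi^*)\Psi=e^{-\sigma\mathsf p^2}w^*\Psi=w^*\Psi+O(\sigma k^{7/2}).$$
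We arrive at the Bogoliubov equations
$$\Pi\big((L+\mathsf p^2+A)w\Psi+Bw^*\Psi\big)=O(t^{7/2+\eta/3}),$$
$$\Pi\big((-L+\mathsf p^2+A)w^*\Psi+Bw\Psi\big)=O(t^{7/2+\eta/3}).$$

Define the functions of $\mathsf p$
$$\mathsf e=\sqrt{(\mathsf p^2+A)^2-B^2}\ge ct^{2+\delta},\qquad\alpha=\frac B{\mathsf p^2+A+\mathsf e},\qquad\mathsf u=(1-\alpha^2)^{-1/2}\le Ct^{-\delta/2}.$$
The first equation minus $\alpha$ times the second is
$$\Pi(L+\mathsf e)(w\Psi+\alpha w^*\Psi)=O(t^{7/2+\eta/3}).$$
The vectors $w\Psi$ and $w^*\Psi$ are orthogonal to $\Psi$. By Lemma 10, their components in the range of $1-P$ are $O(t^{3/2+5\eta/2})$. Since $L\ge0$, we deduce
$$\|w\Psi+\alpha w^*\Psi\|\le Ct^{3/2+\eta/3-\delta}.\tag{5.9}$$

The commutation relations give the identity
$$\|w\Psi\|^2=\|\mathsf uw\Psi\|^2-\|\mathsf u\alpha w^*\Psi\|^2+\frac1{|\Lambda|}\sum_p(\mathsf u\alpha\chi)(p)^2.$$
By (5.9), the first two terms cancel up to $O(t^{3+\eta/3-21\delta})$. Also,
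$$(\mathsf u\alpha)^2=\tfrac12\big((p^2+A)/\mathsf e-1\big)\le Ct^{-\delta}\min(1,t^4/p^4).$$
For large $\Lambda$, the sum is therefore $\partial_A\mathcal B(A,B)+O(t^{4-\delta}/k)$. Finally, $n=\|w\Psi\|^2+\|(1-\chi^2)^{1/2}b\Psi\|^2$, and (4.10) gives
$$n=\mathfrak ds^6+\partial_A\mathcal B(A,B)+O(t^{3+\eta/3-21\delta}).$$
Since $\eta/3-21\delta>\kappa$, Proposition 4 is proved. ∎

## 6. The massive gas: proof of Proposition 5

**Step 1: A gas of paths.** Fix a large time $\mathsf T$. Let $\mathfrak m$ be the following measure on Brownian paths with generator $\Delta$. The starting point has Lebesgue measure, and the birth and death times $-\mathsf T<u<v<\mathsf T$ have density $\nu^2e^{-\nu(v-u)}$. For finite sets $S$ of paths, write $\int dS=\sum_N\frac{z^N}{N!}\int d\mathfrak m^{\otimes N}$.

Given the paths, declare each triple to be an *edge*, independently, with probability $1-\exp(-\int W\,du)$. The integral runs over the times at which all three paths are alive. Let $I(S)$ be the indicator that $S$ contains no edge. The Dyson series in $h$ and the Feynman–Kac formula identify the vacuum expectation of $e^{-2\mathsf T\mathcal H_{\nu,h}}$ with $\mathcal Z=\int\mathbb EI(S)\,dS$.

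Inserting $a_0$ or $a_0^*a_0$ at time zero adds one path $\gamma_0$, with weight $\sqrt z$ or $z$ respectively. It is at the origin at time zero, and runs for an exponential time of rate $\nu$, backwards in the first case and in both directions in the second. The vacuum is not orthogonal to $\Psi$. Hence $s/\sqrt z$ and $\varrho/z$ are the limits as $\mathsf T\to\infty$ of
$$\mathcal Z^{-1}\int\mathbb EI(\{\gamma_0\}\cup S)\,dS,\tag{6.1}$$
where $\mathbb E$ includes the average over $\gamma_0$.

**Step 2: A finite expansion.** Call $S$ *connected* if the edges inside $\{\gamma_0\}\cup S$ connect that set. Define $\Phi$ recursively by
$$I(\{\gamma_0\}\cup S)=\sum_{S'\subset S}\Phi(S')I(S\setminus S').$$
Then $\Phi(S)$ depends only on the edges inside $\{\gamma_0\}\cup S$, and $|\Phi(S)|\le C_{|S|}$. Since $I$ factorises over components, induction shows that $\Phi(S)=0$ unless $S$ is connected. We claim that
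$$\Big|I(\{\gamma_0\}\cup S)-\sum_{|S'|<q}\Phi(S')I(S\setminus S')\Big|\le C_q\sum_{\substack{S''\subset S\text{ connected}\\q\le|S''|\le q+1}}I(S\setminus S'').\tag{6.2}$$

If the component of $\gamma_0$ contains fewer than $q$ other paths, the left side vanishes. Otherwise, every connected $S'$ with $|S'|<q$, including the empty set, can be enlarged one edge at a time to a set $S''$ as on the right. Then $I(S\setminus S')\le I(S\setminus S'')$, and each $S''$ is used at most $2^{q+1}$ times. Since also $I(\{\gamma_0\}\cup S)\le I(S)$, the claim follows.

When (6.2) is integrated, each factor $I(S\setminus S')$ or $I(S\setminus S'')$ integrates independently to $\mathcal Z$. Thus (6.1) has an expansion in $z$ whose $j$-th coefficient is at most $C_jv_j$ and whose remainder is at most $C_q(v_qz^q+v_{q+1}z^{q+1})$, where
$$v_j=\int\mathbb P(S\text{ is connected})\,d\mathfrak m^{\otimes j}(S).$$

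**Step 3: The weight of connected sets.** It remains to show that $v_j\le C_jm^{-j}$. A connected set can be built from $\gamma_0$ by a sequence of edges, each adding one or two new paths. There are finitely many such patterns. We fix one and bound the probability of each of its edges by $\int W\,du$.

On paths alive at a given time, $\mathfrak m$ is dominated by Lebesgue measure for the position at that time, multiplied by the law of a two-sided Brownian motion killed at rate $\nu$. We may therefore sample the collision times, the collision points and the new paths successively. Each edge contributes a normalising factor, and there are two cases.

* An edge with two new paths contributes at most $C$ times the lifetime of the old path. This lifetime has $i$-th moment at most $C_im^{-2i}$.
* An edge with one new path contributes at most $C$ times the time that the two old paths spend within a distance $R_0$. Condition on the older path and on the point where the younger one was attached. The younger path is then Brownian, and $\int_0^\infty e^{-\nu u}\sup_y\int_{B(y,R_0)}G_u\,du\le C$. By the Markov property, this time has $i$-th moment at most $C_i$.

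Hölder's inequality gives a factor $Cm^{-1}$ at most for each new path, as required.

The same argument shows that, for fixed $m$, the sets of space-time diameter at least $D$ contribute $o(1)$ as $D\to\infty$, uniformly in $\mathsf T$ and in large $\Lambda$. The other sets see neither $\mathsf T$ nor $\Lambda$ once these are large. The coefficients therefore converge as $\mathsf T\to\infty$ and as $|\Lambda|\to\infty$. ∎

## Appendix A. Local exclusion: proofs of Lemmas 3 and 6

*Proof of Lemma 3.* We use the cell method of [LY]. Let $Q$ be a cube with side in $[\ell,2\ell]$, and let $Q'$ be the concentric cube of half the side. For $\phi\in H^1(Q^3)$, let $\bar\phi(x)$ be its mean over $(y,z)$. For $x\in Q'$, the Poincaré–Sobolev inequality in dimension six gives
$$|\bar\phi(x)|^2\int W\,dy\,dz\le2\int W|\phi|^2\,dy\,dz+C\|W\|_{L^3(\mathbb R^6)}\int|\nabla_{y,z}\phi|^2\,dy\,dz.$$
The Poincaré inequality gives $\|\phi\|^2\le C\ell^2\|\nabla\phi\|^2+C\ell^6\int_{Q'}|\bar\phi|^2$. So three particles in $Q$ have Neumann energy at least $c\ell^{-6}$. Since $W\ge0$, any $N$ particles in $Q$ have energy at least $c\ell^{-6}\lfloor N/3\rfloor$. Partition $\Lambda$ into such cubes, multiply by $\min_Q\theta$, and sum. ∎

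*Proof of Lemma 6.* Eigenvectors of $L$ have all moments of $\mathcal N$. This is the standard decay estimate for a block tridiagonal operator whose diagonal grows at least linearly in $N$, by (3.1), and whose off-diagonal part grows like $\sqrt N$.

Fix $x_0$, and put $\theta(x)=e^{-t|x-x_0|}$ and $V=1+t^2\mathcal N(\theta)$. Use (4.1) with $l=1$, and drop the term $\int\theta\,a_x^*La_x\ge0$. Since $|\nabla\theta|\le t\theta$ and $\int\theta\le Ct^{-3}$, the Cauchy–Schwarz inequality gives
$$\operatorname{Re}\langle\mathcal N(\theta)\Theta,L\Theta\rangle\ge\frac12\int\theta\big(\|\nabla a_x\Theta\|^2+\|U_x^{1/2}a_x\Theta\|^2\big)\,dx-C\langle\Theta,V\Theta\rangle.$$
Apply Lemma 3 with $\ell^{-3}$ a large fixed multiple of $t$. This yields
$$\operatorname{Re}\langle\mathcal N(\theta)\Theta,L\Theta\rangle\ge2\langle\Theta,V\Theta\rangle-C\|\Theta\|^2.\tag{A.1}$$

Take $\Theta=V^j\Theta_0$ with $j\in\frac12\mathbb N_0$. By the localisation formula, the left side of (A.1) equals $\operatorname{Re}\langle\mathcal N(\theta)V^{2j}\Theta_0,L\Theta_0\rangle$ plus two errors. The kinetic error is the expectation of $\nabla(\mathcal N(\theta)V^j)\cdot\nabla V^j$. This function is at most $Ct^2V^{2j}$, because $|\nabla\mathcal N(\theta)|^2\le V$. The error from the source term is at most
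$$Cht^2\int\theta(x)^2\|V^j\Theta_0\|\|V^{j-1}a_x\Theta_0\|\,dx\le Ct^2\|V^j\Theta_0\|^2.$$

The operator $t^{-2}L$ is a contraction on the range of $P_0=\mathbb 1(L\le t^2)$. Taking the supremum over unit vectors $\Theta_0$ in that range gives
$$2\|V^{j+1/2}P_0\|^2\le\|V^{j+1/2}P_0\|^2+C_j\|V^jP_0\|^2.$$
By induction, $\|\mathcal N(\theta)^jP_0\|\le C_jt^{-2j}$ for all $j$.

Finally, let $u=t^{-2}$. A unit vector in $\operatorname{Ran}P_0$ has the form $T_u\Theta_0$ with $\Theta_0\in\operatorname{Ran}P_0$ and $\|\Theta_0\|\le e$. Iterate (4.3), and use $G_u(\cdot-x_i)\le Ct^3\theta_i$, where $\theta_i$ is centred at $x_i$. The Cauchy–Schwarz and Hölder inequalities give
$$\|\mathcal A_j(\mathbf x)T_u\Theta_0\|^2\le C_j\Big\langle\Theta_0,\prod_{i=1}^j\big(t^3\mathcal N(\theta_i)+t\big)\Theta_0\Big\rangle\le C_jt^j.\qquad∎$$
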